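\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\makeatletter
\renewcommand{\thesubsection}{\thesection(\@roman\c@subsection)}
\makeatother
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\proj}{\mathbb P}
\newcommand{\D}{\mathbb D}
\newcommand{\M}{\mathbb M}
\newcommand{\U}{\mathbf U}
\newcommand{\W}{\mathscr W}
\newcommand{\Wh}{\mathscr W^\hbar}
\newcommand{\Y}{\mathcal Y}
\newcommand{\oY}{\mathring{\mathcal Y}}
\newcommand{\oZ}{\mathring Z}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\cG}{\check G}
\newcommand{\cg}{\check{\mathfrak g}}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Gr}{\mathrm{Gr}}
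\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\can}{\operatorname{can}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\ch}{\operatorname{ch}}

\begin{document}
\title{Parabolic zastava spaces and finite $W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be any parabolic subgroup of a simply connected semisimple group $G$. We construct a homomorphism from the corresponding finite $W$-algebra of the Langlands dual Lie algebra to the $\Ext$-algebra of the $IC$ sheaves of the spaces of based quasi-maps to $G/P$, and show that the costalks of these sheaves form Verma modules. This proves the finite analog of the AGT conjecture, due to Braverman-Feigin-Finkelberg-Rybnikov, which was known in type $A$ and for Borel subgroups. We then realize simple modules as multiplicity spaces of $IC$ sheaves on fixed point sets. In this way Nakajima's composition multiplicity formula is extended from type $A$ to all types, and is refined to a formula for each layer of the Jantzen filtration.
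\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The AGT correspondence \cite{AGT} predicts actions of $W$-algebras on the equivariant intersection cohomology of instanton moduli spaces. Braverman, Feigin, Finkelberg and Rybnikov formulated a finite analog \cite[Conj.~2.9]{BFFR}. Its geometric side is the zastava space $Z^\theta$ of based quasi-maps of degree $\theta$ from $\proj^1$ to $G/P$. Its algebraic side is the finite $W$-algebra $\W=U(\cg,e)$, where $e$ is principal in the Levi subalgebra dual to that of $P$. They proved the conjecture in type $A$, using shifted Yangians. The case of a Borel subgroup $P=B$ is an earlier theorem of Braverman \cite{Bra}.

Nakajima \cite{Nak} turned the type $A$ construction into a homomorphism to a convolution algebra. His main theorem expresses the composition multiplicities of Verma modules through $IC$ sheaves of torus fixed point sets. He pointed out in \cite[\S7(i)]{Nak} that in other types the Laumon resolution is missing, so that one must work with an $\Ext$-algebra and find another way to pass to fixed points. Braverman, Finkelberg and Nakajima \cite{BFN} did this for $P=B$, where $\W=U(\cg)$. They obtained the action from the derived Satake equivalence, and passed to fixed points by hyperbolic restriction. To our knowledge, no action of $\W$ has been constructed for a general pair $(G,P)$.

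In this paper we treat all pairs $(G,P)$. We construct a homomorphism from the Rees algebra of $\W$ to the $\Ext$-algebra of the $IC$ sheaves (Theorem~\ref{thm:hom}). Unlike in \cite{Nak}, we neither invert $\hbar$ nor divide by torsion. We identify costalks and stalks with Verma and dual Verma modules before localization (Theorem~\ref{thm:Verma}), and prove all three parts of the conjecture of \cite{BFFR} (Theorem~\ref{thm:AGT}). Our main result, Theorem~\ref{thm:main}, realizes the simple highest weight modules geometrically and extends Nakajima's multiplicity formula to every type and every complex highest weight. It also identifies the cohomological degree with the position in the Jantzen filtration.

The multiplicities themselves are known to be values of Kazhdan-Lusztig polynomials, by Losev's equivalence \cite{Los} and the results of \cite{MS,Bac} on Whittaker modules. A Jantzen conjecture for Whittaker modules is proved in \cite{ER}. What is new here is the action of $\W$ and the geometric realization of its modules. We do not use those results.

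Two observations replace the Yangian presentation. First, $\W$ is a quotient of an algebra of unipotent invariants $U(\cg)^N$, and the relations all lie in nonpositive Kazhdan degrees. Such relations are easy to check in the $\Ext$-algebra of simple perverse sheaves. Second, an $N$-invariant vector in a representation of $\cG$ gives a canonical morphism into the lowest perverse cohomology of a Hecke transform of an $IC$ sheaf. Through the derived Satake equivalence these morphisms make $U(\cg)^N$ act. The use of that equivalence, and the treatment of fixed points in \S\ref{sec:fixed} and \S\ref{subsec:hyp}, are modelled on \cite{BFN}.

In \S\ref{sec:W} we prove the presentation of $\W$ and recall its Verma modules. Zastava spaces are recalled in \S\ref{sec:zastava}, and their fixed points are described in \S\ref{sec:fixed}. The canonical morphisms are constructed in \S\ref{sec:Hecke}, and the homomorphism in \S\ref{sec:conv}. In \S\ref{sec:std} we identify the standard modules, and in \S\ref{sec:AGT} we prove the finite AGT conjecture. The multiplicity formula is given in \S\ref{sec:simple}.

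\subsection*{Notation}

Let $G\supset P\supset B\supset T$ be a simply connected complex semisimple group, a parabolic subgroup, a Borel subgroup and a maximal torus. Let $L\supset T$ be the Levi factor of $P$, and $\ft=\Lie T$. The Weyl groups are $W$, $W_L$, and the half sums of positive roots are $\rho$, $\rho_L$. Let $\Sigma_P$ be the set of positive roots outside $L$, and let $I$ index the simple ones.

Let $\Lambda=\Z^I$ be the quotient of $X_*(T)$ by the coroots of $L$, ordered by $\Lambda_+=\Z_{\ge0}^I$. The projection $\ft\to\Lambda\otimes\C$ is written $\mu\mapsto\bar\mu$. We put $d(\bar\mu)=\langle2\rho-2\rho_L,\mu\rangle$. The dual groups are $\cG\supset\check L\supset\check T$. The center $\check Z$ of $\check L$ is a torus with character group $\Lambda$.

Cohomology has complex coefficients. We write $R_H=H^*_H(\mathrm{pt})$, $R_{\C^*}=\C[\hbar]$, and
\[
R=R_{L\times\C^*}=\C[\ft]^{W_L}[\hbar].
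\]

\section{Finite $W$-algebras}\label{sec:W}

\subsection{Definition}

Let $e$ be a sum of root vectors for the negative simple roots of $\check L$. It lies in an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $h=-2\rho_L$. For a $\cG$-module $V$, let $V_\mu$, $V_\gamma$ and $V(j)$ be the weight spaces for $\check T$, $\check Z$ and $h$ respectively. If $V_\mu\ne0$ is contained in $V_\gamma(j)$, then
\begin{equation}\label{eq:deg}
j-d(\gamma)=-\langle2\rho,\mu\rangle\in2\Z .
\end{equation}
Let $N\subset\cG$ be the unipotent group with Lie algebra $\fn=\cg(<0)$. If $V$ is irreducible, $V^N$ is the lowest eigenspace of $h$.

Let $\U$ be the $\C[\hbar]$-algebra generated by $\cg$ with relations $xy-yx=\hbar[x,y]$. We use the Kazhdan grading, in which $\deg\hbar=2$ and $\deg\cg(j)=j+2$. Let $\chi\colon\U\to\C$ be the character with $\chi(\hbar)=0$ and $\chi(x)=(e,x)$ for $x\in\cg$, where $(\ ,\ )$ is the Killing form. It vanishes in nonzero degrees and on nonzero $\Lambda$-weights. Set
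\[
\Wh=\Bigl(\U\Big/\sum_{x\in\cg(\le-2)}\U\,(x-\chi(x))\Bigr)^N,\qquad \W=\Wh/(\hbar-1).
\]
By \cite[Th.~4.1]{GG}, $\W$ is the finite $W$-algebra, $\Wh$ is free over $\C[\hbar]$, and $\Wh/\hbar\Wh=\C[e+\cg^f]$. In particular $\Wh$ is nonnegatively graded, with $\C$ in degree $0$.

\subsection{Generators and relations}

\begin{Proposition}\label{prop:pres}
The natural homomorphism $\U^N\to\Wh$ is surjective. Its kernel is the two-sided ideal $J$ generated by the elements $u-\chi(u)$, where $u\in\U^N$ is homogeneous of degree $\le0$.
\end{Proposition}

\begin{proof}
By symmetrization, $\U^N/\hbar\U^N=\C[\cg]^N$. Let $\mathfrak m$ be the maximal ideal of $e$ in this ring. We first show
\begin{equation}\label{eq:cot}
\mathfrak m/\mathfrak m^2=(\cg/[\fn,e])^*.
\end{equation}

Let $r=\dim\fn$, and let $v$ span $\bigwedge^r\fn$. This line is the lowest eigenspace of $h$ in $\bigwedge^r\cg$, say with eigenvalue $-k$. Its stabilizer is the parabolic subgroup $\check Q$ with unipotent radical $N$. The polynomial $D(x)=(v,x^kv)$ on $\cg$ is $\check Q$-semi-invariant, and $D(e)\ne0$ by $\mathfrak{sl}_2$-theory. Let $\cg_D=\{D\neq0\}$.

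The function $(g,x)\mapsto(gv,x^kgv)$ is a section of an ample line bundle on $\cG/\check Q\times\cg$, which is projective over $\cg$. Hence its nonvanishing locus $\cG\times^{\check Q}\cg_D$ is affine. So is the $\check Q/N$-torsor $Y=\cG\times^N\cg_D$ over it. Stabilizers of points of $Y$ are unipotent, and on a closed orbit they are also reductive by Matsushima's theorem. Thus closed orbits are free. They have the maximal dimension, so all orbits are closed. By Luna's slice theorem \cite{Lun}, $Y\to\operatorname{Spec}\C[\cg]^N[D^{-1}]$ is a principal $\cG$-bundle. This gives \eqref{eq:cot}. It also shows that invariants separate the $N$-orbits in $\cg_D$.

Now $\cg=[\fn,e]\oplus\cg^f\oplus\cg(\ge2)$, and linear functions on $\cg(j)$ have degree $2-j$. So the positive degree part of \eqref{eq:cot} is $(\cg^f)^*$. The ring $\U^N/(J,\hbar)$ is nonnegatively graded, with $\C$ in degree $0$, and its cotangent space is this positive part. It is therefore generated by homogeneous elements whose differentials at $e$ form a basis of $(\cg^f)^*$. Their restrictions freely generate $\C[e+\cg^f]$.

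The ideal $J$ maps to zero in $\Wh$ for degree reasons, and we have just seen that $\U^N/J\to\Wh$ is bijective modulo $\hbar$. Both sides are nonnegatively graded and the target is free over $\C[\hbar]$. Hence the map is bijective.
\end{proof}

\subsection{Verma modules}\label{subsec:Verma}

We recall the highest weight theory of \cite[\S\S3, 4, 5.1]{BGK}, stated for Rees algebras.

A homogeneous basis of $\cg^e$ lifts to elements $F_l$, $H_l$, $E_l$ of $\Wh$, of negative, zero and positive $\Lambda$-weight respectively. A lift of a vector in $\cg^e(j)$ has degree $j+2$. Ordered monomials in these elements form a $\C[\hbar]$-basis. The modules
\[
\M=\Wh\Big/\sum\Wh E_l,\qquad\M'=\Wh\Big/\sum F_l\Wh
\]
have the same weight zero part, which is a quotient algebra of the weight zero subalgebra $\Wh_0$. It is identified with $R$ in such a way that the center $\U^{\cG}$ maps to $\C[\ft]^W[\hbar]$ by the Harish-Chandra isomorphism. Each $\xi\in(\ft^*)^{W_L}\subset R$ has a lift $\hat\xi\in\Wh_0$ with $[\hat\xi,u]=\hbar\langle\xi,\gamma\rangle u$ for $u$ of weight $\gamma$.

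The monomials in the $F_l$ form an $R$-basis of $\M$, and those in the $E_l$ form an $R$-basis of $\M'$. Let $\mathsf K$ be the symmetric algebra of $\bigoplus_{\gamma>0}\cg^e_\gamma$, with the Kazhdan grading. Since $\cg_\gamma\cong\cg_{-\gamma}$ as $\mathfrak{sl}_2$-modules, we have isomorphisms of graded $R$-modules
\begin{equation}\label{eq:rank}
\M_{-\theta}\cong\mathsf K_\theta\otimes R\cong\M'_\theta .
\end{equation}

We call $\M$ the universal Verma module and $\M^\vee=\bigoplus_\theta\Hom_R(\M'_\theta,R)$ the universal dual Verma module. Multiplication gives a pairing $\M'_\theta\times\M_{-\theta}\to R$, and hence a homomorphism $\can\colon\M\to\M^\vee$.

Specializing $R$ at $(b,1)$, where $b\in\ft/W_L$, we get $\W$-modules $M(b)$ and $M^\vee(b)$. Their submodules are $\Lambda$-graded because of the elements $\hat\xi$. Every nonzero submodule of $M^\vee(b)$ contains the highest weight line. Thus the image of any nonzero homomorphism $M(b)\to M^\vee(b)$ is the simple quotient $L(b)$ of $M(b)$.

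\begin{Lemma}\label{lem:generic}
The map $\can$ is bijective over the field of fractions of $R$.
\end{Lemma}

\begin{proof}
If $M(b)$ is reducible, it contains a highest weight vector of some weight $b'$ with $\overline{b-b'}\in\Lambda_+\setminus\{0\}$. The action of the center shows $b'\in Wb$. This is impossible for very general $b$. So the determinant of $\can$ on each weight space is nonzero.
\end{proof}

\section{Zastava spaces}\label{sec:zastava}

\subsection{Drinfeld's compactification}

For $i\in I$ let $\mathcal V_i$ be the fundamental representation of $G$, with highest weight $\omega_i$ and highest weight vector $v_i$. For $\theta\in\Lambda$, let $\Y^\theta$ be the stack of $G$-bundles $E$ on $\proj^1$ with invertible subsheaves $\mathcal L_i\subset E\times^G\mathcal V_i$ of degree $-\theta_i$, which generically come from a reduction to $P$. We use reduced structures throughout. The zeros of the inclusions form a $\Lambda_+$-valued divisor, called the defect. The locus $\oY^\theta$ without defect is a connected component of $\operatorname{Bun}_P$. It is smooth of dimension $d(\theta)-\dim P$, and dense in $\Y^\theta$. See \cite[\S1]{BFGM}.

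Adding defect at $0$ gives closed embeddings $\Y^\theta\subset\Y^{\theta'}$ for $\theta\le\theta'$. Let $\Y$ be the union. The group $\C^*$ acts on it through $z\mapsto tz$, where $z$ is the coordinate on $\proj^1$.

Let $\F_\theta$ be the $IC$ complex of $\Y^\theta$, normalized to be the constant sheaf on $\oY^\theta$. There is a unit morphism $\C_{\Y^\theta}\to\F_\theta$. Put $\I_\theta=\F_\theta[d(\theta)]$. We shift the perverse $t$-structure on $\Y$ by $\dim P$, so that all $\I_\theta$ are perverse. The shift from $\F_\theta$ to $\I_\theta$ only records degrees. Our morphisms will have even degree in terms of the $\F_\theta$, and we compose them without signs.

\begin{Theorem}[{\cite[\S7]{BFGM}}]\label{thm:stalk}
The locus in $\Y^\theta$ with a given defect $\sum_k\delta_kx_k$, where the $x_k$ are distinct, is a copy of $\oY^{\theta'}$ with $\theta'=\theta-\sum\delta_k$. The restriction of $\I_\theta$ to it is constant, with stalk $(\bigotimes_k\mathsf K_{\delta_k})^*[d(\theta')]$.
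\end{Theorem}

By \eqref{eq:deg}, the stalks of $\F_\theta$ lie in even degrees.

An \emph{equivariant point} of $\oY^\theta$ is a morphism $y\colon\mathrm{pt}/H\to\oY^\theta/\C^*$, where $H$ is a connected reductive group. The action on the fiber of the $P$-bundle at $0$ gives $H\to P\times\C^*$, and hence $\ch_y\colon R\to R_H$.

\subsection{Based quasi-maps}

For $\theta\in\Lambda_+$, the zastava space $Z^\theta$ consists of tuples
\[
\kappa_i(z)=v_i+\sum_{k=1}^{\theta_i}\kappa_{i,k}z^{-k}\in\mathcal V_i[z^{-1}]\qquad(i\in I)
\]
satisfying the Pl\"ucker relations of $G/P$. Its open subset $\oZ^\theta$ without defect is the space of maps $\proj^1\to G/P$ of degree $\theta$ sending $\infty$ to the base point $o$. Put $Z=\bigcup Z^\theta$. An element $(g,t)\in L\times\C^*$ acts by $\kappa_{i,k}\mapsto t^k\omega_i(g)^{-1}g\kappa_{i,k}$. Thus $\C^*$ contracts $Z$ to the constant map, which we denote by $0$.

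The quotient $Z/P$ is the open part of $\Y$ where $E$ is trivial and there is no defect at $\infty$. So $\I_\theta$ pulls back to the perverse sheaf $IC(Z^\theta)$ if $\theta\in\Lambda_+$, and to zero otherwise. We denote the pull-back by $\I_\theta$ as well.

\section{Fixed points}\label{sec:fixed}

Fix $a\in\ft$. Put $s=(a,1)$, and let $A$ be the smallest subtorus of $T\times\C^*$ with $s\in\Lie A$. No nonzero character of $A$ vanishes on $s$.

Let $G_a\supset T$ be the connected reductive subgroup whose roots are the $\alpha$ with $\alpha(a)\in\Z$, and let $W_a$ be its Weyl group. Let $Q_a\subset G_a$ be the parabolic subgroup given by $\alpha(a)\ge0$, and $U_a^-\subset G_a$ the unipotent subgroup given by $\alpha(a)<0$.

\begin{Proposition}\label{prop:fixed}
\textup{(1)} Points of $Z^A$ have no defect outside $0$. Evaluation at $z=1$ identifies $Z^A$ with the cell $U_a^-o$ in the flag variety $G_ao$. It is a representation of $T$ with weights in $-\Sigma_P$.

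\textup{(2)} For $w\in W_a$, the orbit $Q_awo$ and the class $b=w^{-1}a\in\ft/W_L$ determine each other. The nonempty sets $X_b=Z^A\cap Q_awo$ form a stratification of $Z^A$ by smooth irreducible varieties.

\textup{(3)} $X_b$ is open and closed in $(\oZ^\theta)^A$, where $\theta=\overline{a-b}$. For $x\in X_b$, the map $\ch_x\colon R\to R_A$ followed by evaluation at $s$ is evaluation at $(b,1)$.
\end{Proposition}

\begin{proof}
(1) A point is fixed if and only if $a\kappa_{i,k}=(\omega_i(a)-k)\kappa_{i,k}$ for all $i$, $k$. Then the $v_i$-coordinate of $\kappa_i(z)$ is identically $1$. So $\kappa$ is a polynomial map in $z^{-1}$ to the big cell of $G/P$. In exponential coordinates, the fixed maps are
\[
\kappa(z)=\exp\Bigl(\sum\xi_\alpha z^{-\alpha(a)}\Bigr)o,
\]
where $\alpha\in\Sigma_P$ satisfies $\alpha(a)\in\Z_{>0}$, and $\xi_\alpha\in\Lie G$ has weight $-\alpha$.

(2) Both objects are parametrized by the double coset of $w$ modulo the stabilizer of $a$ and $W_L$. Since $\Lie G_a=\Lie Q_a\oplus\Lie U_a^-$, the map $Q_a\times Z^A\to G_ao$ is smooth. Hence the $X_b$ form a stratification, and their closures are normal because Schubert varieties are. By (1), a cocharacter of $T$ contracts each closure to $o$. So the closures are connected, and therefore irreducible.

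(3) Suppose $\kappa(1)=qwo$ with $q\in Q_a$. The lowest eigenvalue of $a$ occurring in $qwv_i$ is $\omega_i(b)$. Hence $\kappa_i$ has degree $\omega_i(a-b)$ in $z^{-1}$. Moreover $\kappa(0)=q_0wo$, where $q_0$ is the Levi component of $q$. As $q_0$ centralizes $a$, the element $a$ acts on the fiber $q_0wP$ by $w^{-1}a=b$. This class is locally constant on $(\oZ^\theta)^A$.
\end{proof}

Let $\mathcal P(a)$ be the finite set of $b$ with $X_b\ne\emptyset$. It contains $a$, and $X_a=\{0\}$.

\section{Hecke correspondences}\label{sec:Hecke}

\subsection{The Satake equivalence}

Let $\Gr=G((z))/G[[z]]$, and let $S_V$ be the perverse sheaf attached to a $\cG$-module $V$. Thus $V=H^*(\Gr,S_V)$, and the compatibility of $H^*$ with tensor products is defined by fusion \cite[\S6]{MV}.

Consider the orbit of $z^\mu$ under the loop group of the unipotent radical of $B$. By \cite[\S3]{MV}, the compactly supported cohomology of $S_V$ on it lies in degree $\langle2\rho,\mu\rangle$, and the cohomology with supports in it lies in degree $-\langle2\rho,\mu\rangle$. Both have dimension $\dim V_\mu$. We normalize $\check T$ so that the latter is $V_\mu$.

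Let $\Gr_\gamma$ be the union of the orbits with $\bar\mu=\gamma$. The unions $\Gr_{\le\gamma}$ and $\Gr_{<\gamma}$ are closed, and
\begin{equation}\label{eq:MV}
H^*_{\Gr_{\le\gamma}}(S_V)=V_{\le\gamma}\subset V,\qquad H^*_{\Gr_\gamma}(S_V)=V_\gamma .
\end{equation}
By \eqref{eq:deg}, $V_\gamma(j)$ lies in cohomological degree $j-d(\gamma)$.

The derived Satake equivalence \cite[\S2]{BF} gives $\C[\hbar]$-linear isomorphisms, natural in $V$,
\begin{equation}\label{eq:BF}
\Ext^*_{G[[z]]\rtimes\C^*}(S_V,S_\C)\cong\Hom_{\cG}(V,\U).
\end{equation}
They are graded if $\cg$ and $\hbar$ are put in degree $2$. We use three properties.
\begin{enumerate}
\item[(S1)] $(\phi*\phi')(v\otimes v')=\phi(v)\phi'(v')$.
\item[(S2)] For $V=\C$, \eqref{eq:BF} is the Harish-Chandra isomorphism, composed with $a\mapsto\varepsilon a$ on $\ft$. The sign $\varepsilon$ depends only on conventions, and we leave it undetermined for now.
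\item[(S3)] The map $V\to\C$ induced by $\phi$ on nonequivariant cohomology is $v\mapsto\psi(\phi(v))$. Here $\psi$ is the character of $\U$ given by $\hbar=0$ and a principal nilpotent element of $\cg^*$.
\end{enumerate}
Property (S1) says that the equivalence is monoidal. Property (S3) is the identification of cohomology with Kostant reduction, taken at the origin of the Kostant slice. For degree reasons, $\psi|_{\cg}$ is supported on the positive simple root spaces. We normalize the root vectors in $e$ so that $\chi$ and $\psi$ agree on $\Lie\check L$.

\subsection{Hecke functors}

Let $\mathcal H$ classify pairs of points of $\Y$ identified over $\proj^1\setminus\{0\}$, and let $p,q\colon\mathcal H\to\Y$ be the projections. Both are fibrations with fiber $\Gr$. An equivariant complex $S$ on $\Gr$ gives a complex on $\mathcal H$, also denoted by $S$, which restricts to $S$ on the fibers of $q$. The restriction of $S_V$ to a fiber of $p$ is isomorphic to $S_{V^*}$. The formula
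\[
\mathcal G*S=p_*(q^*\mathcal G\otimes S)
\]
defines the usual right action of the derived Satake category on $\C^*$-equivariant complexes on $\Y$. It commutes with Verdier duality $\D$. The functor $*S_{V^*}$ is adjoint to $*S_V$ on both sides, and can be written as $q_!(p^*(\ )\otimes\D S_V)$.

For $y\in\oY^\theta$, trivialize the $P$-bundle near $0$. This identifies $q^{-1}(y)$ with $\Gr$. Under $p$, the preimages of $\oY^{\theta+\gamma}$ and $\Y^{\theta+\gamma}$ in this fiber are $\Gr_\gamma$ and $\Gr_{\le\gamma}$.

The following is a variant of the Hecke property in \cite{BG}.

\begin{Proposition}\label{prop:Hecke}
${}^pH^j(\I_\theta*S_V)\cong\bigoplus_\gamma V_\gamma(j)\otimes\I_{\theta+\gamma}$.
\end{Proposition}

\begin{proof}
We work over an arbitrary open substack of finite type of $\operatorname{Bun}_G$. By \eqref{eq:deg} it is enough to show that
\[
K=\F_\theta*S_V\quad\text{and}\quad K'=\bigoplus_\mu V_\mu\otimes\F_{\theta+\bar\mu}[\langle2\rho,\mu\rangle]
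\]
are isomorphic there. By the decomposition theorem $K$ is semisimple.

Take $y\in\Y$, and identify $p^{-1}(y)$ with $\Gr$ using the $P$-bundle obtained by saturating $y$. The map $q$ does not change the defect outside $0$. By Theorem~\ref{thm:stalk}, the restriction of $q^*\F_\theta$ to $\Gr_{-\gamma}$ is therefore constant, with stalk $(\F_{\theta+\gamma})_y$. This stratum contributes $H^*_c(\Gr_{-\gamma},S_{V^*})\otimes(\F_{\theta+\gamma})_y$ to $K_y$. All contributions lie in even degrees, so the spectral sequence degenerates. Hence $K_y$ and $K'_y$ have the same graded dimension. The same computation in families shows that the cohomology sheaves of $K$ on each $\oY^{\theta'}$ are iterated extensions of constant sheaves, since $P[[z]]$ is connected.

Choose $\theta'$ maximal among the indices occurring in $K'$. Then $\oY^{\theta'}$ is open in the common support of $K$ and $K'$. The restriction of $K$ to it is semisimple, and hence constant. So $K$ and $K'$ contain the same shifts of $\F_{\theta'}$. Remove these summands from both and repeat.
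\end{proof}

\subsection{Leading terms}

Let $\varphi\colon\F_{\theta+\gamma}\to\F_\theta*S_V[m]$ be a morphism. Composing it with the unit gives a class
\[
[\varphi]\in H^m_{p^{-1}(\Y^{\theta+\gamma})}(\mathcal H,q^*\F_\theta\otimes S_V).
\]
Its restriction to $q^{-1}(y)$, for $y\in\oY^\theta$, is a vector $\cl(\varphi)\in V_{\le\gamma}$ by \eqref{eq:MV}. This vector is independent of the choices, as $\oY^\theta$ and $P[[z]]$ are connected. We call its component in $V_\gamma$ the \emph{leading term} of $\varphi$.

\begin{Lemma}\label{lem:lead}
Suppose that $V(j)=0$ for $j<-k$. Then the leading term gives an isomorphism
\[
\Ext^{-k}_{\C^*}(\I_{\theta+\gamma},\I_\theta*S_V)\cong V_\gamma(-k).
\]
\end{Lemma}

\begin{proof}
By Proposition~\ref{prop:Hecke}, the left side is $\Hom(\I_{\theta+\gamma},{}^pH^{-k}(\I_\theta*S_V))$. So we may forget the equivariance, and the two sides have the same dimension.

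By adjunction the left side is $\Hom(K,\I_\theta[-k])$, where $K=\I_{\theta+\gamma}*S_{V^*}$ lies in perverse degrees $\le k$. By the support condition for $IC$ sheaves, $H^{k-d(\theta)}(K_y)$ is the multiplicity space of $\I_\theta$ in ${}^pH^k(K)$. Hence taking the stalk at $y$ identifies the left side with the dual of $H^{k-d(\theta)}(K_y)$.

Up to shift, $K_y=R\Gamma(\Gr,p^*\F_{\theta+\gamma}\otimes\D S_V)$. The stratum $\Gr_\gamma$ is open in the support of $p^*\F_{\theta+\gamma}$, so there is a map from $H^*_c(\Gr_\gamma,\D S_V)=V_\gamma^*$ to $H^*(K_y)$. It is injective by the degeneration in the previous proof. The leading term map is its transpose, and so is surjective.
\end{proof}

For irreducible $V$ and $v\in V^N\cap V_\gamma(j)$, let
\[
\iota_v\in\Ext^j_{\C^*}(\I_{\theta+\gamma},\I_\theta*S_V)
\]
be the morphism with leading term $v$. We suppress $\theta$ from the notation. We extend the definition to all $V$ and all $v\in V^N$ by linearity and naturality in $V$.

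\subsection{Multiplicativity}

The next identity is similar to the Drinfeld-Pl\"ucker structures used for semi-infinite $IC$ sheaves (see \cite{DL}). Here the unipotent group comes from $h$ rather than from $P$.

\begin{Proposition}\label{prop:mult}
For $v\in V^N$ and $v'\in V'^N$ we have $(\iota_v*S_{V'})\circ\iota_{v'}=\iota_{v\otimes v'}$.
\end{Proposition}

\begin{proof}
We may assume that $V$, $V'$ are irreducible and that $v$, $v'$ have weights $\gamma$, $\gamma'$. Then $v\otimes v'$ lies in the lowest eigenspace of $h$. By Lemma~\ref{lem:lead}, it suffices to show that the left side has leading term $v\otimes v'$. We do so by moving the second modification along $\C\subset\proj^1$.

Fix $y\in\oY^\theta$ and trivialize its $P$-bundle over $\C$. Let $\widetilde\Gr\to\C$ classify a point $x$, a modification of $y$ at $0$, and a further modification at $x$. Its fiber over $0$ is the convolution variety, and its other fibers are $\Gr\times\Gr$. Let $\pi\colon\widetilde\Gr\to\Y$ record the first modification.

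Translations of $\C$ act on $\Y^{\theta+\gamma}$. They identify the family of Hecke correspondences at $x$ over this stack with the constant family. Thus $[\iota_{v'}]$ extends over all $x$, and pulls back to a class
\[
\beta\in H^*(\widetilde\Gr,\pi^*\F_{\theta+\gamma}\otimes S_{V'}).
\]
By adjunction and restriction to $q^{-1}(y)$, the morphism $\iota_v$ gives a morphism from $\pi^*\F_{\theta+\gamma}$ to a shift of $S_V$. Applying it to $\beta$ we get $c\in H^*(\widetilde\Gr,S_V\tilde\boxtimes S_{V'})$. Its restriction $c_0$ to the fiber over $0$ is $\cl((\iota_v*S_{V'})\circ\iota_{v'})$. By the fusion definition of the tensor structure, $c_0=c_1$ in $V\otimes V'$.

The first modification has no defect at $x=1$. Hence $\beta_1$ is a class with supports in $\Gr_{\le\gamma}\times\Gr_{\le\gamma'}$, and $c_1\in V_{\le\gamma}\otimes V'_{\le\gamma'}$. So the component of $c_1$ of weight $\gamma+\gamma'$ lies in $V_\gamma\otimes V'_{\gamma'}$. It can be computed after removing $\Gr_{<\gamma}$ and $\Gr_{<\gamma'}$ from the two factors.

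On this open set $\pi^*\F_{\theta+\gamma}$ is the constant sheaf on $\Gr_\gamma$. Thus $\beta_1$ becomes an element of $H^*(\Gr_\gamma)\otimes V'_{\gamma'}$, whose restriction to each point of $\Gr_\gamma$ is the leading term $v'$. Since $v'$ has the lowest cohomological degree in $V'_{\gamma'}$, this element is $1\otimes v'$. Finally $\iota_v$ sends $1$ to $v$.
\end{proof}

\section{Convolution algebra}\label{sec:conv}

We define the convolution algebra by
\[
\mathscr A=\bigoplus_{k\in\Z,\ \gamma\in\Lambda}\ \prod_{\theta\in\Lambda}\Ext^k_{\C^*}(\I_{\theta+\gamma},\I_\theta).
\]
Its summand indexed by $(k,\gamma)$ has degree $k$ and weight $\gamma$. By pull-back, $\mathscr A$ maps to the analogous $L\times\C^*$-equivariant $\Ext$-algebra of the sheaves $IC(Z^\theta)$.

\begin{Theorem}\label{thm:hom}
There is a unique homomorphism of $\C[\hbar]$-algebras $\Xi\colon\Wh\to\mathscr A$ such that
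\begin{equation}\label{eq:Xi}
\Xi(\phi(v))=(\mathrm{id}*\phi)\circ\iota_v
\end{equation}
for all $\phi\in\Hom_{\cG}(V,\U)$ and $v\in V^N$. It preserves degrees and weights.
\end{Theorem}

\begin{proof}
We have $\U^N=\bigoplus_V\Hom_{\cG}(V,\U)\otimes V^N$, with $V$ running over irreducible modules. So \eqref{eq:Xi} defines a $\C[\hbar]$-linear map $\U^N\to\mathscr A$ preserving degrees and weights. By naturality the formula holds for all $V$. By Proposition~\ref{prop:mult} and (S1),
\begin{align*}
\Xi(\phi(v))\,\Xi(\phi'(v'))
&=(\mathrm{id}*\phi*\phi')\circ(\iota_v*S_{V'})\circ\iota_{v'}\\
&=(\mathrm{id}*\phi*\phi')\circ\iota_{v\otimes v'}
=\Xi(\phi(v)\phi'(v')).
\end{align*}

By Proposition~\ref{prop:pres}, it remains to show that $\Xi(u)=\chi(u)$ for homogeneous $u=\phi(v)$ of degree $\le0$. The $\I_\theta$ are pairwise nonisomorphic simple perverse sheaves. So both sides vanish unless $u$ has degree $0$ and weight $0$. In that case $\Xi(u)$ is a scalar on each $\I_\theta$. By (S3) this scalar is $\psi(\phi(\cl(\iota_v)))$, and $\cl(\iota_v)\in v+V_{<0}$. The character $\psi$ vanishes on negative weights of $\U$, and agrees with $\chi$ in weight $0$. Hence the scalar is $\chi(u)$.
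\end{proof}

\section{Standard modules and Verma modules}\label{sec:std}

Let $y\colon\mathrm{pt}/H\to\oY^{\theta_0}/\C^*$ be an equivariant point, and let $j\colon\oY^{\theta_0}\to\Y$ be the inclusion. We define the \emph{standard} and \emph{costandard} modules by
\[
\Delta_y=\bigoplus_\theta H^*_H(y^*j^!\I_\theta),\qquad\nabla_y=\bigoplus_\theta H^*_H(y^*j^*\I_\theta).
\]
They are $\Wh$-modules through $\Xi$. Only the terms with $\theta\ge\theta_0$ are nonzero. The term $\theta=\theta_0$ is $R_H$ in both cases. We call it the top term, and shift degrees so that its generator has degree $0$.

By Theorem~\ref{thm:stalk}, duality and parity, the terms with $\theta=\theta_0+\delta$ are the free graded modules
\begin{equation}\label{eq:free}
\mathsf K_\delta\otimes R_H\quad\text{and}\quad\mathsf K_\delta^*\otimes R_H
\end{equation}
respectively. Their formation commutes with a change of $H$.

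\begin{Theorem}\label{thm:Verma}
Regard $R_H$ as an $R$-algebra through $\ch_y$. Then
\[
\Delta_y\cong\M\otimes_RR_H,\qquad\nabla_y\cong\M^\vee\otimes_RR_H,
\]
and the natural map $\Delta_y\to\nabla_y$ is $\can$.
\end{Theorem}

\begin{proof}
\emph{Step 1.} We first study the action of $\Wh_0$ on the top term. Let $V$ be irreducible, and let $u=\phi(v)$ with $v\in V^N$ of weight $0\in\Lambda$. The $P[[z]]\rtimes\C^*$-equivariant cohomology of $S_V$ with supports in $\Gr_0$ is free over $R$ by parity. Its nonequivariant version is the $\Lambda$-weight zero part of $V$, in which $v$ has the lowest degree. So $v$ has a unique homogeneous equivariant lift $\tilde v$. Let $\eta(u)\in R$ be the image of $\tilde v$ under $\phi$.

The $H$-equivariant leading term of $\iota_v$ at $y$ is the restriction of $\tilde v$, by the same uniqueness. Hence $u$ acts on the top term by $\ch_y(\eta(u))$, where $\eta$ is independent of $y$ and $\theta_0$.

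For $y=0\in Z$ and $H=L\times\C^*$, the map $\ch_y$ is the identity. The $E_l$ kill the top term. Therefore $\eta$ factors through a $\C[\hbar]$-algebra endomorphism of $R$, again denoted by $\eta$. By (S2) it is given by $\varepsilon$ on $\C[\ft]^W$. As $\ft\times\C$ is irreducible, there is a single $w\in\varepsilon W$ such that $\eta(r)(a,\hbar)=r(wa,\hbar)$ for all $r\in R$. In particular $\eta$ is injective.

\emph{Step 2.} We prove the theorem with $\ch_y\circ\eta$ in place of $\ch_y$. Acting on the top term of $\Delta_y$, and on the projection of $\nabla_y$ to its top term, we obtain homomorphisms
\begin{equation}\label{eq:two}
\M\otimes_RR_H\to\Delta_y,\qquad\M'\otimes_RR_H\to\nabla_y^*,
\end{equation}
where $*$ is the termwise $R_H$-dual. The natural pairing of $\nabla_y^*$ and $\Delta_y$ pulls back to the pairing which defines $\can$. We must show that both maps are bijective.

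Suppose first that $y$ is induced from a $T$-bundle and that $H=T\times\C^*$, with $\C^*$ acting trivially on the fiber at $0$. Such a point exists for every $\theta_0$. Then $\ch_y\circ\eta$ is injective. By Lemma~\ref{lem:generic} both maps \eqref{eq:two} are injective. By \eqref{eq:rank} and \eqref{eq:free}, their sources and targets have the same finite dimension in each degree and weight. So they are bijective.

They remain bijective when the equivariance is forgotten. The nonequivariant maps are the stalks of maps between local systems on the connected stack $\oY^{\theta_0}$. Hence they are bijective at every point. The graded Nakayama lemma and freeness now give the assertion for every equivariant point.

\emph{Step 3.} We show that $\eta$ is the identity. Let $a$ be a regular dominant cocharacter. Then $Z^A$ is the big cell of $G/P$, and $\mathcal P(a)$ is the image of $Wa$. Take $b\in Wa$ and $x\in X_b$, and put $\theta=\overline{a-b}$.

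Since $\C^*$ contracts $Z$, the module $\nabla_0$ for the group $A$ is $\bigoplus_{\theta'}H^*_A(Z,\I_{\theta'})$. Restriction to $x$ is a homomorphism $\nabla_0\to\nabla_x$. It sends the unit class of $Z^\theta$ to the top generator. Specialize at $s$ and compare the eigenvalues of the elements $\hat\xi$. By Step 2 and Proposition~\ref{prop:fixed}(3), we get $\overline{wa}-\theta=\overline{wb}$. Thus $\overline{w(a-b)}=\overline{a-b}$. The differences $a-b$ span $\ft$, so $w$ fixes $(\ft^*)^{W_L}$ pointwise.

Applied to $P=B$, this gives $1\in\varepsilon W$. The sign $\varepsilon$ does not depend on $P$, so $w\in W$ for every $P$. An element of $W$ fixing $(\ft^*)^{W_L}$ pointwise belongs to $W_L$.
\end{proof}

\section{The finite AGT conjecture}\label{sec:AGT}

This section is not needed for \S\ref{sec:simple}.

\subsection{Statement}

We recall two definitions from \cite[\S2]{BFFR}, taking the positive restricted roots to be those in $\Lambda_+$.

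A \emph{Whittaker vector} is a common eigenvector, in the completed Verma module, of the generators $E_l$ whose weights are basis vectors of $\Lambda=\Z^I$. In each such weight the eigenvalue is required to be nonzero in the top Kazhdan degree and zero in lower degrees.

Let $\sigma_0$ be the Cartan anti-involution of $\cg$, composed with a representative of the longest element of $W_L$ so that it preserves $\chi$. It maps $\Wh$ to its right-handed version, which is identified with $\Wh$ through BRST cohomology \cite[\S2.3]{BGK}. The \emph{Shapovalov form} is the contravariant form for the resulting anti-automorphism $\varsigma$, with value $1$ on the highest weight vector. An element $u\in\U^N$ is a BRST cocycle which represents its own class in both versions. So $\varsigma$ is induced by the restriction of $\sigma_0$ to $\U^N$.

\begin{Theorem}\label{thm:AGT}
\textup{(1)} There are isomorphisms of $\Wh$-modules
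\[
\bigoplus_\theta IH^*_{L\times\C^*,c}(Z^\theta)\cong\M,\qquad\bigoplus_\theta IH^*_{L\times\C^*}(Z^\theta)\cong\M^\vee .
\]
Over the field of fractions of $R$, both are the universal Verma module.

\textup{(2)} The sum $\sum_\theta1^\theta$ of the unit classes is a Whittaker vector.

\textup{(3)} After twisting the action by an element of $\check Z$, the Shapovalov form in degree $\theta$ is $(-1)^{|\theta|}$ times the intersection form, where $|\theta|=\sum\theta_i$.
\end{Theorem}

The twist in (3) does not affect (1) or (2). Up to the convention for the sign of $\hbar$, this is \cite[Conj.~2.9]{BFFR}. Part (1) is Theorem~\ref{thm:Verma} for $y=0$, together with Lemma~\ref{lem:generic}. For the other parts we need to compare different $\theta$.

\subsection{Independence of the degree}\label{subsec:indep}

Let $\Y'\subset\Y$ be the locus without defect at $\infty$. A point of $\Y'$ defines a $P$-bundle near $\infty$. Fix $\mu\in X_*(T)$. Let $\Y''$ classify a point of $\Y'$ together with a modification of this $P$-bundle at $\infty$, lying in the orbit of the loop $\mu$ under the arc group of $P$.

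The two projections $\pi_1,\pi_2\colon\Y''\to\Y'$ are smooth and surjective with connected fibers. They commute with the Hecke correspondence at $0$. We have $\pi_1^{-1}(\Y^\theta)=\pi_2^{-1}(\Y^{\theta+\bar\mu})$, and hence $\pi_1^*\F_\theta=\pi_2^*\F_{\theta+\bar\mu}$. Both pull-backs are fully faithful on perverse sheaves on $\Y'$, so they are bijective on the groups in Lemma~\ref{lem:lead}. They also preserve leading terms. Therefore $\pi_1^*\iota_v=\pi_2^*\iota_v$, with the index $\theta$ on the left and $\theta+\bar\mu$ on the right. The same follows for each $\Xi(u)$, and for morphisms obtained from $\iota_v$ by duality and adjunction.

\subsection{The Whittaker vector}

We prove (2). Let $E_l$ lift a vector in $\cg^e_\gamma(j)$. As a morphism from $\F_{\theta+\gamma}$ to $\F_\theta$ it has degree $j+2-d(\gamma)$. By \eqref{eq:deg} this equals $2-\langle2\rho,\mu\rangle$ for a positive root $\mu$ of $\cg$. So the degree is negative, and $E_l$ kills all unit classes, unless $E_l$ lifts a simple root vector.

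For each $i\in I$ the $i$-th simple root vector commutes with $e$. It gives the unique generator $E_l$ of top degree in its weight $\gamma$. On $\Y$ we have $E_l1^{\theta+\gamma}=c_i1^\theta$ for a scalar $c_i$, which is independent of $\theta$ by \S\ref{subsec:indep}. If $c_i$ were zero, then $1^\gamma\in\M^\vee$ would be killed by all generators of positive weight. This is impossible, as $1^\gamma$ is nonzero and does not lie in the highest weight line.

\subsection{The Shapovalov form}

We prove (3). Let $S^t$ be the rigid dual of $\D S$ in the derived Satake category. This operation is covariant, and it reverses convolution. Verdier duality followed by adjunction gives a transposition
\[
\Ext^*(\I_{\theta'},\I_\theta*S)\to\Ext^*(\I_\theta,\I_{\theta'}*S^t),\qquad\varphi\mapsto\varphi^t,
\]
which is natural in $S$ and reverses compositions. For $S=S_\C$, the operator $\varphi^t$ is adjoint to $\varphi$ under the intersection form.

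Both dualities respect fusion. Hence $S_V^t=S_{V^\tau}$ as tensor functors, where $V^\tau$ is the twist of $V$ by an automorphism $\tau$ of $\cG$. Define $\sigma\colon\U\to\U$ by $\sigma(\phi(v))=\phi^t(v)$ for all $\phi$ and all $v\in V$. By (S1) it is an anti-automorphism. It is the identity on $\U^{\cG}$, and $\sigma\circ\Ad\tau(g)=\Ad g\circ\sigma$. It preserves the grading used in \eqref{eq:BF}, so it preserves $\cg$.

By Lemma~\ref{lem:lead} and \S\ref{subsec:indep}, we have $\iota_v^t=\iota_{\nu(v)}$ for a natural bijection $\nu\colon V^N\to(V^\tau)^N$ which is independent of $\theta$. It preserves $h$-weights and negates $\Lambda$-weights. By Proposition~\ref{prop:mult} it respects tensor products. So it defines an equivariant isomorphism of algebras $\C[\cG/N]\cong\C[\cG/\tau(N)]$, and hence an isomorphism of the open orbits in their spectra. Thus $\nu$ is the action of an element of $\cG$.

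Changing $\tau$ by an inner automorphism, we may assume $\nu=\mathrm{id}$ and $\tau(N)=N$. The action on the spaces $V^N$ then shows that $\tau(h)\in h+\fn$, and that $\tau(\xi)\in-\xi+\fn$ for $\xi\in\Lie\check Z$. After a further conjugation by $N$ we have $\tau(h)=h$, and consequently $\tau(\xi)=-\xi$. Now $\sigma$ preserves $h$-weights, negates $\Lambda$-weights, and satisfies
\[
\Xi(u)^t=\Xi(\sigma(u))\qquad(u\in\U^N).
\]
In degree $0$ this gives $\chi\circ\sigma=\chi$ on $\U^N$. The functional $\chi\circ\sigma$ corresponds to some $e'\in\cg(2)$. Since invariants separate orbits in $\cg_D$, we have $e'\in Ne\subset e+\cg(\le1)$. So $e'=e$.

The automorphism $\sigma_0^{-1}\sigma$ is trivial on the center of $\U$, so it is inner. It preserves every $\cg_\gamma(j)$ and fixes $e$, so it is given by an element of $\check Z$. Therefore the ratio of the intersection form to the Shapovalov form is a character of $\theta$. Twisting the action by $c\in\check Z$ multiplies this ratio by $\theta(c)^{\pm2}$. As $\check Z$ is a torus, we can make the ratio equal to $(-1)^{|\theta|}$. This completes the proof of Theorem~\ref{thm:AGT}.

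\section{Simple modules}\label{sec:simple}

We fix $a\in\ft$ and use the notation of \S\ref{sec:fixed}. For $c\in\mathcal P(a)$, let $IC(X_c)$ be the perverse $IC$ sheaf of the closure of $X_c$, with constant coefficients. We write $i_x$ for the inclusion of a point $x$.

\subsection{Hyperbolic restriction}\label{subsec:hyp}

The nonzero weights of $A$ on the coordinates $\kappa_{i,k}$ define a locally finite family of hyperplanes in the real affine space $\{\hbar=1\}$ of $\Lie A$. A rational point outside them gives a cocharacter of $A$ with fixed point set $Z^A$. Let $\Phi$ be the hyperbolic restriction for this cocharacter, and let $i\colon Z^A\to Z$ be the inclusion.

We use two general facts, for which we refer to \cite[\S2]{BFN}. First, by Braden's theorem \cite{Brd}, $\Phi\I_\theta$ is a direct sum of shifts of simple $T\times\C^*$-equivariant perverse sheaves. Second, there are natural morphisms $i^!\to\Phi\to i^*$. By the localization theorem, the induced maps
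\begin{equation}\label{eq:loc}
H^*_{A'}(i_x^!\I_\theta)\to H^*_{A'}(i_x^!\Phi\I_\theta),\qquad
H^*_{A'}(i_x^*\Phi\I_\theta)\to H^*_{A'}(i_x^*\I_\theta)
\end{equation}
are bijective after localization at $s$. Here $A'$ is any subtorus of $T\times\C^*$ which contains $A$ and fixes $x$.

\begin{Lemma}
There is an equivariant decomposition
\begin{equation}\label{eq:dec}
\Phi\I_\theta\cong\bigoplus_{c\in\mathcal P(a)}L_{c,\theta}\otimes IC(X_c)
\end{equation}
with finite dimensional graded vector spaces $L_{c,\theta}$. We have $L_{c,\theta}\neq0$ for $\theta=\overline{a-c}$.
\end{Lemma}

\begin{proof}
Since $\Phi\I_\theta$ is semisimple and $A$ acts trivially on $Z^A$, its $A$-equivariant cohomology sheaf is $\mathcal H^*(\Phi\I_\theta)\otimes R_A$. By Theorem~\ref{thm:stalk} and parity, that of $i^*\I_\theta$ is, on each $X_b$, an iterated extension of constant sheaves of free $R_A$-modules. The two agree after specialization at $s$, by \eqref{eq:loc}. So $\mathcal H^*(\Phi\I_\theta)$ is a local system on $X_b$ whose simple subquotients are constant. Hence every simple summand of $\Phi\I_\theta$ is a shift of some $IC(X_c)$.

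For $\theta=\overline{a-c}$, the stratum $X_c$ is a fixed component of the smooth open subset $\oZ^\theta$. So $\Phi\I_\theta$ is a shifted local system of rank one on it.
\end{proof}

Fix such decompositions and put $L_c=\bigoplus_\theta L_{c,\theta}$. We have
\[
\Ext^*_A(IC(X_b),IC(X_c))=\Ext^*(IC(X_b),IC(X_c))\otimes R_A .
\]
Applying $\Phi$ to $\Xi$ and specializing at $s$, we make $\W$ act on $\bigoplus_\theta\Phi\I_\theta$ by nonequivariant $\Ext$ classes. Between the sheaves $IC(X_c)$ there are no classes of negative degree, and only scalars in degree $0$. So the components of degree $0$ make each $L_c$ a $\W$-module, as in \cite[\S8.6]{CG}.

\subsection{IC sheaves}

Let $\zeta\in X_*(T)$ satisfy $\alpha(\zeta)>0$ for all $\alpha\in\Sigma_P$. Make $\mathcal O=\C[t]_{(t)}$ an $R$-algebra by evaluation at $(a+t\zeta,1)$. The \emph{Jantzen filtration} $J^kM(a)$ is the image in $M(a)$ of
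\[
\{m\in\M\otimes_R\mathcal O\mid\can(m)\in t^k\,\M^\vee\otimes_R\mathcal O\}.
\]

The following is our main result. Since $a$ is arbitrary and belongs to $\mathcal P(a)$, it covers every Verma module.

\begin{Theorem}\label{thm:main}
Let $G$, $P$ and $a\in\ft$ be arbitrary, and let $b,c\in\mathcal P(a)$.

\textup{(1)} The multiplicity space $L_c$ is the simple module $L(c)$.

\textup{(2)} For any $x\in X_b$,
\[
[M(b):L(c)]=\dim H^*(i_x^!IC(X_c)),
\]
and every composition factor of $M(b)$ has its highest weight in $\mathcal P(a)$.

\textup{(3)} The layers of the Jantzen filtration are semisimple. More precisely,
\[
J^kM(a)/J^{k+1}M(a)\cong\bigoplus_{c\in\mathcal P(a)}L(c)\otimes H^k(i_0^!IC(X_c)).
\]
\end{Theorem}

\begin{proof}
(1) Let $x\in X_b$. The complexes $j^!\I_\theta$ have locally constant cohomology on the smooth variety $\oZ^{\overline{a-b}}$. So the Thom isomorphism identifies $\bigoplus_\theta H^*_A(i_x^!\I_\theta)$ with $\Delta_x$. By Theorem~\ref{thm:Verma}, Proposition~\ref{prop:fixed}(3) and \eqref{eq:loc}, we obtain
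\begin{equation}\label{eq:std}
M(b)\cong\bigoplus_cL_c\otimes H^*(i_x^!IC(X_c)),\qquad
M^\vee(b)\cong\bigoplus_cL_c\otimes H^*(i_x^*IC(X_c)).
\end{equation}
Here $\W$ acts on the right hand sides by the $\Ext$ classes above.

Let $j_b\colon X_b\to Z^A$ be the inclusion. By the Thom isomorphism on $X_b$, we may replace $i_x^!$ by $i_x^*j_b^!$ in the first formula. Then $j_b^!\to j_b^*$ gives a homomorphism $M(b)\to M^\vee(b)$. It is the identity on $L_b$. It is zero on the terms with $c\ne b$, by the support and cosupport conditions. So its image is the nonzero module $L_b$. By \S\ref{subsec:Verma}, $L_b\cong L(b)$.

(2) In \eqref{eq:std}, the subspaces
\begin{equation}\label{eq:filt}
\bigoplus_cL_c\otimes H^{\ge k}(i_x^!IC(X_c))
\end{equation}
are submodules. Only the components of degree $0$ act on the successive quotients, which are therefore $\bigoplus_cL(c)\otimes H^k(i_x^!IC(X_c))$.

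(3) We show that \eqref{eq:filt} is the Jantzen filtration when $x=0$. The use of the hard Lefschetz theorem for this purpose goes back to Grojnowski \cite{Gro}. Apply Theorem~\ref{thm:Verma} and \eqref{eq:loc} for $T\times\C^*$, and restrict to the line $s+t\zeta$. As $A$ acts trivially on $Z^A$, the map $\can$ over $\mathcal O$ is the sum over $c$ of $\mathrm{id}_{L_c}$ tensored with
\begin{equation}\label{eq:HL}
H^*_{\C^*}(i_0^!IC(X_c))\to H^*_{\C^*}(i_0^*IC(X_c)),
\end{equation}
localized at $t=0$. Here $\C^*$ acts through $\zeta$, and $t$ is its equivariant parameter.

For $c=a$ this map is the identity. Let $c\ne a$. By Proposition~\ref{prop:fixed}(1), all weights of $\zeta$ on $Z^A$ have the same sign. By \cite[\S14]{BL}, \eqref{eq:HL} is then a minimal free resolution of the intersection cohomology of the projective variety $(\overline{X_c}\setminus\{0\})/\C^*$. The grading of this cohomology is centered at $-1$, and $t$ acts as a nonzero multiple of an ample class. By the hard Lefschetz theorem, it is a direct sum of modules $\C[t]/t^k$ generated in degree $-k$. So in suitable homogeneous bases, \eqref{eq:HL} sends each basis vector of degree $k$ to $t^k$ times a basis vector. Hence $J^kM(a)$ is \eqref{eq:filt}.
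\end{proof}

\begin{Remark}
In type $A$, the spaces $\oZ^\theta$ are the regular parts of handsaw quiver varieties \cite[\S3]{Nak}. Their fixed components $X_b$ are the regular parts of graded quiver varieties, and Theorem~\ref{thm:main}(2) becomes the formula of \cite[\S8(i)]{Nak}. We have not compared $\Xi$ with the homomorphism given there on Yangian generators, and we do not claim that $\Xi$ is surjective.
\end{Remark}

\subsection{KL polynomials}

We finally recover the known numerical form of the multiplicities. Suppose that $\alpha(a)\ge0$ for all positive roots of $G_a$. Every highest weight has the form $xa$ with such an $a$ and with $x\in W_a$. The orbit $Q_ao$ is closed, and $Z^A$ is a transversal slice to it. So $Z^A$ meets every $Q_a$-orbit in $G_ao$. Moreover $IC(X_{ya})$ is, up to shift, the restriction of the $IC$ sheaf of the Schubert variety $\overline{Q_ay^{-1}o}$.

Let $x,y\in W_a$ be longest in their double cosets in $(W_L\cap W_a)\backslash W_a/\operatorname{Stab}(a)$. By \cite{KL}, Theorem~\ref{thm:main}(2) gives
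\[
[M(xa):L(ya)]=P_{x,y}(1),
\]
where $P_{x,y}$ is the Kazhdan-Lusztig polynomial of $W_a$.

\begin{thebibliography}{BFGM}

\bibitem[AGT]{AGT} L.~F. Alday, D.~Gaiotto and Y.~Tachikawa, \emph{Liouville correlation functions from four-dimensional gauge theories}, Lett. Math. Phys. \textbf{91} (2010).

\bibitem[Bac]{Bac} E.~Backelin, \emph{Representation of the category $\mathcal O$ in Whittaker categories}, Int. Math. Res. Not. (1997).

\bibitem[BL]{BL} J.~Bernstein and V.~Lunts, \emph{Equivariant sheaves and functors}, Lecture Notes in Math. 1578, Springer, 1994.

\bibitem[BF]{BF} R.~Bezrukavnikov and M.~Finkelberg, \emph{Equivariant Satake category and Kostant-Whittaker reduction}, Mosc. Math. J. \textbf{8} (2008), arXiv:0707.3799.

\bibitem[Brd]{Brd} T.~Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups \textbf{8} (2003).

\bibitem[Bra]{Bra} A.~Braverman, \emph{Instanton counting via affine Lie algebras I}, arXiv:math/0401409.

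\bibitem[BFFR]{BFFR} A.~Braverman, B.~Feigin, M.~Finkelberg and L.~Rybnikov, \emph{A finite analog of the AGT relation I: finite $W$-algebras and quasimaps' spaces}, Comm. Math. Phys. \textbf{308} (2011), arXiv:1008.3655.

\bibitem[BFGM]{BFGM} A.~Braverman, M.~Finkelberg, D.~Gaitsgory and I.~Mirkovi\'c, \emph{Intersection cohomology of Drinfeld's compactifications}, Selecta Math. \textbf{8} (2002), 381--418; erratum, \textbf{10} (2004), 429--430.

\bibitem[BFN]{BFN} A.~Braverman, M.~Finkelberg and H.~Nakajima, \emph{Kazhdan-Lusztig conjecture via zastava spaces}, arXiv:2007.09799.

\bibitem[BG]{BG} A.~Braverman and D.~Gaitsgory, \emph{Geometric Eisenstein series}, Invent. Math. \textbf{150} (2002), 287--384.

\bibitem[BGK]{BGK} J.~Brundan, S.~M. Goodwin and A.~Kleshchev, \emph{Highest weight theory for finite $W$-algebras}, Int. Math. Res. Not. (2008), arXiv:0801.1337.

\bibitem[CG]{CG} N.~Chriss and V.~Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.

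\bibitem[DL]{DL} G.~Dhillon and S.~Lysenko, \emph{Semi-infinite parabolic IC-sheaf}, arXiv:2310.06386.

\bibitem[ER]{ER} J.~N. Eberhardt and A.~Romanov, \emph{Two proofs of a Jantzen conjecture for Whittaker modules}, arXiv:2407.16330.

\bibitem[GG]{GG} W.~L. Gan and V.~Ginzburg, \emph{Quantization of Slodowy slices}, Int. Math. Res. Not. (2002).

\bibitem[Gro]{Gro} I.~Grojnowski, \emph{Jantzen filtrations}, unpublished note, 1996.

\bibitem[KL]{KL} D.~Kazhdan and G.~Lusztig, \emph{Schubert varieties and Poincar\'e duality}, Proc. Sympos. Pure Math. \textbf{36} (1980).

\bibitem[Los]{Los} I.~Losev, \emph{On the structure of the category $\mathcal O$ for $W$-algebras}, arXiv:0812.1584.

\bibitem[Lun]{Lun} D.~Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France \textbf{33} (1973).

\bibitem[MS]{MS} D.~Mili\v ci\'c and W.~Soergel, \emph{The composition series of modules induced from Whittaker modules}, Comment. Math. Helv. \textbf{72} (1997).

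\bibitem[MV]{MV} I.~Mirkovi\'c and K.~Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. \textbf{166} (2007).

\bibitem[Nak]{Nak} H.~Nakajima, \emph{Handsaw quiver varieties and finite $W$-algebras}, Mosc. Math. J. \textbf{12} (2012).

\end{thebibliography}
\end{document}
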